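\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPbar}{\overline{\mathbb{C}P}{}^2}
\newcommand{\sss}{(S^2\!\times\! S^2)}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\s}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R^+}
\newcommand{\swc}{\mathbb{SW}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\TDiff}{TDiff}
\DeclareMathOperator{\Homeo}{Homeo}
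\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\BF}{BF}
\DeclareMathOperator{\Th}{Th}

\title[Exotic families in every degree]{Exotic families of diffeomorphisms in every degree via Bauer--Furuta invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a closed simply connected $4$-manifold $Z$ for which the kernel of $\pi_j(\Diff(Z))\to\pi_j(\Homeo(Z))$ is infinitely generated for every $j>0$. Earlier constructions reached only finitely many degrees on a given manifold, all of the same parity. Every closed simply connected $4$-manifold acquires this property for all $j\geq 6$ after a number of stabilizations that does not depend on $j$.

The families are obtained by composing a bounded range of spherical families with periodic elements in the homotopy groups of spheres, and they are detected by a relative Bauer--Furuta invariant. The same families give infinite generation in all large degrees for spaces of embedded $2$-spheres and of positive scalar curvature metrics.
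\end{abstract}
\maketitle

\section{Introduction}

The diffeomorphism group of a closed simply connected manifold of even dimension at least six has finitely generated homotopy groups~\cite{BKK}. Gauge theory has shown, one degree at a time, that dimension four is different. Ruberman~\cite{Ru99} found infinitely generated Torelli groups, Baraglia~\cite{Ba-mcg} and Konno~\cite{Ko-moduli} found infinitely generated mapping class groups, and Baraglia~\cite{Ba-K3} and Lin~\cite{Lin} found infinitely generated fundamental groups.

The strongest result in higher degrees is due to Auckly and Ruberman~\cite[Theorem 1.1]{AR}. Write $\Diff^0$ and $\Homeo^0$ for the identity components, and set
\[
K_j(Z)=\ker\left[\pi_j(\Diff^0(Z))\to\pi_j(\Homeo^0(Z))\right].
\]
For each $p>0$ they construct a manifold $Z^p$ such that $K_j(Z^p)$ has a $\Z^\infty$ summand when $0<j\le p$ and $j\equiv p\pmod 2$. They prove parallel statements in homology. Both restrictions on $j$ come from the method. A count of Seiberg--Witten solutions over $S^{j+1}$ requires $j\equiv b^+\pmod 2$, and each new parameter uses up a summand $S^2\times S^2$, so that $Z^p$ grows with $p$.

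Our main result is that a single manifold has infinitely generated $K_j$ with neither restriction.

\begin{theorem}\label{T:main}
Let $Z=65\,\CP^2\cs 322\,\CPbar$. The following hold for \emph{every} $j>0$.
\begin{enumerate}
\item The groups $\pi_j(\Diff^0(Z))$ and $K_j(Z)$ are infinitely generated. For $j\neq2$, each has a summand $C^\infty$, where $C$ is a non-trivial cyclic group.
\item The groups $H_j(\Diff^0(Z))$ and $\ker[H_j(\Diff^0(Z))\to H_j(\Homeo^0(Z))]$ have $\Z^\infty$ summands.
\end{enumerate}
\end{theorem}

Apart from a few low degrees, every sufficiently stabilized manifold behaves in this way. Let $\TDiff(Z)$ be the group of diffeomorphisms acting trivially on homology.

\begin{theorem}\label{T:stable}
Let $X$ be a closed simply connected smooth $4$-manifold, and let $p>0$. For all sufficiently large $n$, the manifold $Z=X\cs n\sss$ has the following properties.
\begin{enumerate}
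\item The groups $\pi_j(\Diff^0(Z))$ and $K_j(Z)$ are infinitely generated for every $j\geq6$. For $j\geq 7$, each has a summand $C^\infty$ with $C$ cyclic and non-trivial. If $b^+(Z)\equiv1\pmod{16}$, then Theorem~\ref{T:main}(1) holds for $Z$ and every $j>0$.
\item If $b^+(Z)$ is odd, then Theorem~\ref{T:main}(2) holds for $Z$ and every $j>0$.
\item For $0<j\le p$ with $j\equiv b^+(Z)\pmod2$, there are $\Z^\infty$ summands in $\pi_j(\Diff^0(Z))$, $H_j(\Diff^0(Z))$ and $H_{j+1}(B\TDiff(Z))$, and in the kernels of their maps to $\pi_j(\Homeo^0(Z))$, $H_j(\Homeo^0(Z))$ and $H_{j+1}(B\Homeo(Z))$.
\end{enumerate}
\end{theorem}

Item (3) is the conclusion of Auckly and Ruberman in positive degrees. We include it to show that it holds on the same manifolds as the new items (1) and (2).

To our knowledge, no closed simply connected $4$-manifold was previously known to have infinitely generated $\pi_j(\Diff)$ for infinitely many $j$. The results recorded in Konno's survey~\cite{Ko-survey} choose the manifold after the degree. The configuration space integrals of Watanabe~\cite{Wa} and Lin--Xie~\cite{LX} apply to a fixed manifold in arbitrary degree, but they give a finite lower bound on the rank in each degree.

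The proof starts with topologically trivial bundles over $S^k$, for $k\le24$, that have odd Seiberg--Witten invariants. These come from a variant of the commutator construction of~\cite{AR}. We compute their invariants by comparing them with bundles over tori of the kind used in~\cite{KL,Ko-moduli}, to which the gluing formula of Baraglia and Konno~\cite{BK-glue} applies.

The new step is to pull these bundles back by maps $\theta\colon S^{j+1}\to S^k$. This raises the degree without changing the manifold. For $j+1>k$ the pullbacks have no numerical invariants, but a Bauer--Furuta invariant detects them. When the Dirac index is even, its non-equivariant value is the product $\eta\theta$ with the Hopf class. Adams' periodic families supply enough $\theta$ with $\eta\theta\ne0$ to reach all large degrees, and the circle action takes care of the remaining low ones.

Family versions of the Bauer--Furuta invariant~\cite{BF} were developed in~\cite{Sz,BK-BF}, and have been applied to mapping classes in, for example,~\cite{KM,LM,Ba-odd,KPT}. The appearance of $\eta$ goes back to Bauer~\cite{Bauer}. The idea of reaching infinitely many homotopy groups of a diffeomorphism group by composing with Adams' elements was used in high dimensions by Crowley--Schick~\cite{CS} and Crowley--Schick--Steimle~\cite{CSS}.

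\begin{remark}\label{R:main}\leavevmode
\begin{enumerate}
\item In large degrees the homotopy classes we construct have $2$-power order. We do not know whether $\pi_j(\Diff^0(Z))$ has infinite \emph{rank} for infinitely many $j$, and we do not extend the range of degrees for $H_*(B\TDiff(Z))$.
\item All of our spherical families are the identity on a ball, and they become trivial after one stabilization (Proposition~\ref{P:families}).
\item The manifold in Theorem~\ref{T:main} has not been optimized. A much smaller one suffices if we ask only for infinitely many degrees, as the next statement shows.
\end{enumerate}
\end{remark}

\begin{corollary}\label{C:K3}
The group $K_j(K3\cs2\sss)$ is infinitely generated for every $j\equiv3\pmod 8$.
\end{corollary}

As in~\cite{AR}, the families have consequences for embeddings and for the space $\cR(Z)$ of metrics of positive scalar curvature.

\begin{theorem}\label{T:apps}
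Let $X$ be a closed simply connected smooth $4$-manifold, and let $Z=X\cs n\sss$ with $n$ sufficiently large. The following groups are infinitely generated for all $j\geq6$, and for all $j\geq1$ if $b^+(Z)\equiv1\pmod{16}$:
\begin{enumerate}
\item $\pi_{j+1}(\Emb(S^2,Z\cs\sss))$, based at the sphere $S^2\times\mathrm{pt}$ in the last summand;
\item $\pi_j(\cR(Z),g)$, for any $g\in\cR(Z)$.
\end{enumerate}
Item (2) also holds for the space of metrics of positive Ricci curvature.
\end{theorem}

For example, if $n\equiv1\pmod{16}$ is large, then every homotopy group of every component of $\cR(\cs^n\sss)$ is infinitely generated. The corresponding result of~\cite{AR}, which extends~\cite{Ru01}, covers a bounded range of degrees of one parity. Kang, Park and Taniguchi~\cite{KPT} recently showed that $\cR(S^4)$ has \emph{non-trivial} homotopy groups in infinitely many degrees.

Section~\ref{S:inv} defines the invariants, and Sections~\ref{S:nucleus} and~\ref{S:families} construct the families. Theorems~\ref{T:main} and~\ref{T:stable} and Corollary~\ref{C:K3} are proved in Section~\ref{S:calc}, and Theorem~\ref{T:apps} in Section~\ref{S:apps}. The homotopy theory is deferred to Section~\ref{S:homotopy}.

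\smallskip\noindent
{\bf Conventions:} Manifolds are smooth and oriented, and diffeomorphisms preserve orientation. The notation $C^\infty$ means a countably infinite direct sum, and ``infinitely generated'' means not finitely generated. A subscript $\partial$ indicates maps that are the identity near the boundary, and $M^\circ$ is $M$ with an open ball removed. For $j>0$ we identify $\pi_j(\Diff^0(Z))$ with $\pi_{j+1}(B\Diff(Z))$ by clutching. The letters $\eta$ and $\nu$ denote the Hopf maps and their suspensions.

\section{Stable cohomotopy invariants of families}\label{S:inv}

Let $Z$ be closed and simply connected, with a fixed homology orientation. Fix $k\geq2$, and let $\cS_k$ be the set of $\mathrm{Spin}^c$ structures whose Seiberg--Witten moduli space has formal dimension $-k$. The Dirac operator of each $\s\in\cS_k$ has complex index
\begin{equation}\label{E:d}
d=\frac{c_1(\s)^2-\sigma(Z)}{8}=\frac{b^+(Z)+1-k}{2}.
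\end{equation}
We assume throughout that $d$ is an integer and that $d\geq2$.

\subsection{Numerical invariants}
The equations depend on \emph{data} $\varpi=(g,\omega)$, consisting of a metric and a perturbing $2$-form. The data form a contractible space $\Pi$. Let $\Pi^\emptyset\subset\Pi$ consist of those data for which no $\s\in\cS_k$ has a solution, either reducible or irreducible. This subspace is invariant under $\Diff(Z)$. It is non-empty by generic transversality, since $b^+>0$ and the formal dimension is negative.

Let $\Diff(Z,\s)$ be the group of diffeomorphisms preserving the isomorphism class of $\s\in\cS_k$. Since $b^+(Z)\geq k+2$, Konno~\cite{Ko-classes} defines classes
\[
\swc(\s)\in H^k(B\TDiff(Z);\Z),\qquad \swc^{\Z/2}(\s)\in H^k(B\Diff(Z,\s);\Z/2),
\]
which agree mod $2$ on $B\TDiff(Z)$. On a bundle over a closed $k$-manifold they count the solutions for generic fiberwise data.

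\begin{lemma}\label{L:finite}
Given fiberwise data on a bundle with compact base and structure group $\TDiff(Z)$, only finitely many $\s\in\cS_k$ have a solution on some fiber.
\end{lemma}
\begin{proof}
The usual a priori estimate bounds $\|F_A^+\|_{L^2}$ independently of $\s$ and of the fiber. By~\eqref{E:d}, $c_1(\s)^2$ is constant on $\cS_k$, so $\|F_A^-\|_{L^2}$ is bounded as well. Hence $c_1(\s)$ lies in a bounded subset of the lattice $H^2(Z;\Z)$.
\end{proof}

Thus the classes $\swc(\s)$ combine to give a homomorphism
\begin{equation}\label{E:swtotal}
\swc\colon H_k(B\TDiff(Z))\to\bigoplus_{\cS_k}\Z .
\end{equation}

\subsection{The target groups}
Let $S^1$ act trivially on $\R$ and by multiplication on $\C$. We write $\{-,-\}^{S^1}$ for equivariant homotopy classes, stabilized by these two representations, and we put
\[
\cA^d_m=\{S^m\wedge S^{\C^d},S^{2d-1}\}^{S^1}.
\]
These groups form a graded module over the stable stems $\pi_*^s$, and forgetting the action gives a module map $\cA^d_m\to\pi^s_{m+1}$. We have $\{S^i,S^b\}^{S^1}=0$ for $b>i$. As in~\cite[\S3]{BF}, the cofibration $S(\C^d)_+\to S^0\to S^{\C^d}$ therefore gives isomorphisms with stable cohomotopy groups,
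\begin{equation}\label{E:gysin}
\cA^d_m\cong\pi_s^{2d-2-m}(\CP^{d-1})\qquad\text{for } m\le 2d-3,
\end{equation}
compatible with the action of $\pi_*^s$.

In particular $\cA^d_0\cong\Z$. A generator $\gamma$ is the suspension of the composite
\begin{equation}\label{E:gamma}
S(\C^d)\to\CP^{d-1}\to\CP^{d-1}/\CP^{d-2}=S^{2d-2}.
\end{equation}
To find the integer represented by a map, deform the map so that it has no fixed zeros and is transverse to $0$, and count the orbits of zeros with sign.

\subsection{Invariants of homotopy groups}\label{s:BF}
We use the finite-dimensional approximation of~\cite[\S2]{BF}, in the family form of~\cite{Sz,BK-BF}, and we keep track of a subset of the base over which there are no solutions.

Let $E\to B$ be a $Z$-bundle over a compact base, with a vertical $\mathrm{Spin}^c$ structure restricting to $\s$ and with fiberwise data. Suppose that there are no solutions over a closed subcomplex $B_0$. Choose reference connections and impose the Coulomb condition. The equations become an $S^1$-equivariant map of Hilbert bundles
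\[
f=l+c\colon\mathcal V\to\mathcal W,
\]
where $l$ is fiberwise linear and Fredholm, $c$ is compact, and $f^{-1}(0)$ is bounded.

Choose a disk bundle $D\subset\mathcal V$ containing $f^{-1}(0)$ in its interior. Since $f$ is proper on $D$, there is a $\delta>0$ with $\|f\|\geq\delta$ on the union of the boundary sphere bundle and $D|_{B_0}$. Trivialize $\mathcal W$. Choose a finite-dimensional subrepresentation $W$ of its fiber that is transverse to $l$ and whose orthogonal projection $p_W$ satisfies $\|(1-p_W)c\|<\delta$ on $D$. Then $V=l^{-1}(W)$ is a vector bundle, with
\begin{equation}\label{E:index}
[V]-[W]=[\operatorname{ind}(\text{Dirac})]-[H^+].
\end{equation}
The map $l+p_Wc\colon D\cap V\to W$ has no zeros on the sphere bundle or over $B_0$. Collapsing the complement of a small ball in $W$, we obtain an equivariant map
\begin{equation}\label{E:approx}
\Th(V)/\Th(V|_{B_0})\to S^W .
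\end{equation}

For $B_0=\emptyset$ this is the usual family invariant. The standard homotopies comparing different choices of $W$ are non-zero wherever $\|f\|\geq\delta$. So the stable class of~\eqref{E:approx} is independent of the choices for general $B_0$ as well. The construction commutes with pullback, because all of the choices can be pulled back. Applying it over $B\times I$ shows that it is invariant under deformations of the data having no solutions over $B_0$.

Now take $(B,B_0)=(D^{j+1},S^j)$ with $j\geq1$. The bundle $V$ is trivial, and the homology orientation determines a stable trivialization of~\eqref{E:index} up to homotopy. Since $b^+-k=2d-1$, the map~\eqref{E:approx} is an element of
\[
\{S^{j+1}\wedge S^{\C^d},S^{b^+}\}^{S^1}=\cA^d_{j+1-k}.
\]
Fix $\varpi_0\in\Pi^\emptyset$. Applying this construction to the product bundle, for all $\s\in\cS_k$ at once, gives
\begin{equation}\label{E:BFdata}
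\pi_j(\Pi^\emptyset,\varpi_0)\cong\pi_{j+1}(\Pi,\Pi^\emptyset,\varpi_0)\longrightarrow\bigoplus_{\cS_k}\cA^d_{j+1-k}.
\end{equation}
If $\s$ has no solutions over the whole disk, then~\eqref{E:approx} factors through the case $B_0=B$ and so vanishes. By Lemma~\ref{L:finite}, the values do lie in the direct sum.

The map~\eqref{E:BFdata} is a homomorphism. Indeed, a concatenation of two cubes of data has no solutions over their common face. Adding that face to $B_0$ factors~\eqref{E:approx} through the pinch map.

\begin{definition}\label{D:BF}
The homomorphism $\BF\colon\pi_j(\Diff^0(Z))\to\bigoplus_{\cS_k}\cA^d_{j+1-k}$ is the composite of~\eqref{E:BFdata} with the homomorphism induced by the orbit map $h\mapsto h^*\varpi_0$. Its components are written $\BF(-,\s)$.
\end{definition}

The use of the orbit map follows Ruberman~\cite{Ru98,Ru01}. No upper bound on $j$ is needed, because reducible solutions are allowed over the interior of the disk. Everything below holds for each choice of $\varpi_0$, so we need not compare different choices.

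We can also compute $\BF(a,\s)$ from the bundle over $S^{j+1}$ classified by $a$. Choose fiberwise data equal to $\varpi_0$ over the base point, and pull back by the quotient map $D^{j+1}\to S^{j+1}$. In a trivialization over the disk, the boundary data are $\alpha(x)^*\varpi_0$, where $\alpha$ is the clutching function. So this family over $(D^{j+1},S^j)$ represents $\BF(a,\s)$.

\subsection{A composition formula}

\begin{theorem}\label{T:composition}
Suppose that $a\in\pi_k(B\Diff(Z))$ is trivial in $\pi_k(B\Homeo(Z))$. Then for every $\theta\in\pi_{j+1}(S^k)$ and $\s\in\cS_k$,
\[
\BF(a\circ\theta,\s)=\pm\langle\swc(\s),a\rangle\;\gamma\theta\ \in\ \cA^d_{j+1-k}.
\]
On the right, $\theta$ stands for its stable class.
\end{theorem}
\begin{proof}
Let $E\to S^k$ be the smooth bundle classified by $a$. The first point is that its index bundle is trivial. A topological trivialization gives a map $\rho\colon E\to Z$ that is the identity on the base fiber. The vertical tangent bundle $T_vE$ is stably isomorphic to $TE$. Stiefel--Whitney classes and rational Pontryagin classes are topological invariants of closed manifolds (the latter by Novikov's theorem), so those of $T_vE$ are pulled back from $Z$ by $\rho$.

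In particular, $T_vE$ has a $\mathrm{Spin}^c$ structure with first Chern class $\rho^*c_1(\s)$. By the families index theorem, the Chern character of its Dirac index is the fiber integral of $\rho^*(e^{c_1(\s)/2}\widehat A(Z))$. This vanishes in positive degrees. The Chern character is injective on $K(S^k)$, so the index is stably trivial as a complex bundle. The bundle $H^+$ is trivial as well, since the maximal positive subspaces of $H^2(Z;\R)$ form a contractible space.

Choose data on $E$ equal to $\varpi_0$ over the base point, and apply Section~\ref{s:BF} with $(B,B_0)=(S^k,*)$. By~\eqref{E:index}, after enlarging $W$ we can choose an equivariant trivialization $V\cong S^k\times V_0$. Then~\eqref{E:approx} is a map
\[
F\colon S^k\wedge S^{V_0}\to S^W,
\]
representing an element of $\cA_0^d=\Z\gamma$. Its composite with $\Th(V)\to S^k\wedge S^{V_0}$ is the ordinary family Bauer--Furuta map of $E$. By the comparison theorem of Baraglia and Konno~\cite{BK-BF}, the signed count of orbits of zeros of that map is the family Seiberg--Witten invariant. Hence $[F]=\pm\langle\swc(\s),a\rangle\gamma$.

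Finally, pull back the bundle, the data, the approximation and the trivialization along $D^{j+1}\to S^{j+1}\xrightarrow{\theta}S^k$. The result computes $\BF(a\circ\theta,\s)$, and its map~\eqref{E:approx} is $F\circ(\theta\wedge1)$.
\end{proof}

\section{Diffeomorphisms of a stabilized nucleus}\label{S:nucleus}

This section recalls the diffeomorphisms of~\cite[\S3]{AR}, which descend from those of~\cite{Ru98,BK-glue}, in a form supported in a nucleus.

Let $N$ be the nucleus of the $K3$ surface~\cite{Go-nuclei}, a regular neighborhood of a cusp fiber and a section. It is simply connected and spin, and its boundary is an integral homology sphere. Its intersection form is hyperbolic, with a basis represented by tori of square zero: the fiber, and the fiber plus the section.

For $q\geq1$, let $N_q$ be the logarithmic transform of $N$ of multiplicity $2q+1$. It is again simply connected and spin, with the same boundary and a hyperbolic form. The class $f_q\in H_2(N_q)$ of the multiple fiber is non-zero and has square zero. Put $U=N\cs\sss$, and let $A,B$ be the classes of the two factors of $S^2\times S^2$.

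\begin{lemma}\label{L:phi}
There is a diffeomorphism $\varphi_q\colon N_q\cs\sss\to U$ that is the identity near the boundary and preserves the classes $A$ and $B$.
\end{lemma}
\begin{proof}
The stable diffeomorphism is well known~\cite{Go-sums,BS}; we recall why it can be taken relative to the boundary. The logarithmic transform is the product of a circle with an integral Dehn surgery, with coefficient $2q+1$, on a vanishing cycle in the fiber. Its trace is a cobordism from $N$ to $N_q$ that is a product along the boundary and has one $2$-handle and one $3$-handle. The vanishing disk induces the framing $-1\equiv 2q+1\pmod 2$, so the cobordism is spin. Both ends are simply connected, so the middle level is both $N\cs\sss$ and $N_q\cs\sss$.

Since the form of $N$ is unimodular and indefinite, Wall's diffeomorphisms~\cite{Wall-diff} realize every isometry of $H_2(U)$. They are composites of diffeomorphisms supported in $\sss^\circ$ and diffeomorphisms obtained by dragging a surgery circle through the interior of $N$. They are therefore the identity near $\partial U$, and we use one to correct the images of $A$ and $B$.
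\end{proof}

An embedded sphere $S$ of square $\pm2$ determines a reflection $R_S$ supported near $S$, and isotopic spheres determine isotopic reflections. Represent $A\pm B$ by the standard spheres $S_\pm\subset\sss^\circ$, and let $r=R_{S_+}R_{S_-}$. Extended by the identity, $r$ acts as $-1$ on the span of $A$ and $B$ and trivially on its orthogonal complement. Define
\[
r_q=\varphi_q\,r\,\varphi_q^{-1},\qquad \beta_q=r_q\,r^{-1}\ \in\ \Diff_\partial(U).
\]

\begin{proposition}[{compare \cite[Proposition 3.4]{AR}}]\label{P:beta}
The diffeomorphism $\beta_q$ is trivial in $\pi_0(\Homeo_\partial(U))$ and in $\pi_0(\Diff_\partial(U\bs\sss^\circ))$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:phi}, $\beta_q$ acts trivially on $H_2(U)$. For a simply connected $4$-manifold bounded by a homology sphere, the action on $H_2$ determines a homeomorphism up to isotopy relative to the boundary~\cite[Theorem A]{OP}. This gives the first statement.

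For the second, we use the theorem of~\cite{AKMRS}: homologous non-characteristic spheres with simply connected complements in a simply connected $4$-manifold become smoothly isotopic after one stabilization. The spheres $S_+$ and $\varphi_q(S_+)$ are homologous, and each meets some square-zero sphere transversely in one point. So the theorem applies to them, and likewise to $S_-$ and $\varphi_q(S_-)$. Hence $r_q=R_{\varphi_q(S_+)}R_{\varphi_q(S_-)}$ is isotopic to $r$ in $U\bs\sss^\circ$, relative to the boundary.
\end{proof}

\section{Spherical families and the manifolds that carry them}\label{S:families}

\subsection{From tori to spheres}
Let $W_k=U_1\bs\cdots\bs U_k$ be a boundary sum of $k$ copies of $U$. Fix $q\geq1$, and put $q_1=q$ and $q_i=1$ for $i>1$. Let $b_i$ be the copy of $\beta_{q_i}$ supported in $U_i$. The $b_i$ commute, so they define a map $\tau_k\colon T^k\to B\Diff_\partial(W_k)$.

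The next proposition is a version of the commutator construction of~\cite[\S4.1]{AR}. Property (1) will replace the parameterized gluing analysis used there.

\begin{proposition}\label{P:families}
For each $k\geq1$ there is a class $a_k[q]\in\pi_k(B\Diff_\partial(W_k))$ such that:
\begin{enumerate}
\item its Hurewicz image is $\pm(\tau_k)_*[T^k]$;
\item it is trivial in $\pi_k(B\Homeo_\partial(W_k))$;
\item it is trivial in $\pi_k(B\Diff_\partial(W_k\bs\sss^\circ))$, where the new summand is attached to $U_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $k=1$, take the class of $b_1$ and apply Proposition~\ref{P:beta}. Suppose that $a_k[q]$ has been constructed. The homomorphism
\begin{equation}\label{E:product}
\Diff_\partial(W_k)\times\Diff_\partial(U_{k+1})\to\Diff_\partial(W_{k+1}),
\end{equation}
applied to $a_k[q]$ and $b_{k+1}$, gives a map $F\colon S^k\times S^1\to B\Diff_\partial(W_{k+1})$. We have $W_k\subset W_k\bs\sss^\circ\subset W_{k+1}$, so $F|_{S^k\times *}$ is null-homotopic by (3). Extend $F$ over
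\[
P=(S^k\times S^1)\cup(D^{k+1}\times *).
\]
Let $w\colon S^{k+1}\to P$ be the attaching map of the top cell of $D^{k+1}\times S^1$, and define $a_{k+1}[q]=[F\circ w]$. Since $w_*[S^{k+1}]=\pm[S^k\times S^1]$, property (1) follows from the inductive hypothesis.

Let $G$ be $\Homeo_\partial(U_{k+1})$ for property (2), and $\Diff_\partial(U_{k+1}\bs\sss^\circ)$ for property (3). The composite of~\eqref{E:product} with the map to the group in question factors through $\Diff_\partial(W_k)\times G$. By Proposition~\ref{P:beta}, the loop defined by $b_{k+1}$ bounds a disk in $BG$. So after this composition, $F$ extends over $(S^k\times D^2)\cup(D^{k+1}\times *)$. That space is contractible, and therefore $F\circ w$ becomes null-homotopic.
\end{proof}

\subsection{Admissible manifolds}

\begin{definition}
A manifold $Z$ is \emph{$k$-admissible} if $Z\cong Y\cs k\sss$, where $Y$ is a closed simply connected symplectic manifold with $b^+(Y)\geq3$ that contains $k$ disjoint copies of $N$.
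\end{definition}

In this case the index in~\eqref{E:d} is $d=(b^+(Y)+1)/2\geq2$. Place one summand $S^2\times S^2$ in each nucleus, and join the nuclei by arcs. This embeds $W_k$ in $Z$, and we regard $a_k[q]$ as an element of $\pi_k(B\Diff(Z))$.

We need manifolds that are $k$-admissible for several $k$ at once. The $K3$ surface contains three disjoint nuclei, one of which belongs to a given elliptic fibration~\cite{GM}. Taking fiber sums along the fiber of that nucleus, we see that the elliptic surface $E(m)$ contains $2\lfloor m/2\rfloor$ disjoint copies of $N$ in the complement of a regular fiber.

\begin{proposition}\label{P:explicit}
The manifold $65\,\CP^2\cs322\,\CPbar$ is $k$-admissible for $k=2,4,\dots,22$.
\end{proposition}
\begin{proof}
Put $m=33-k/2\geq22$ and $Y=E(m)\cs(4k-7)\CPbar$. This manifold contains at least $22$ disjoint nuclei, and $b^+(Y)=65-k$ and $b^-(Y)=322-k$. Since $Y$ is not spin, $Y\cs k\sss\cong Y\cs k\CP^2\cs k\CPbar$. Finally, $E(m)\cs\CP^2$ is a connected sum of copies of $\CP^2$ and $\CPbar$~\cite{Mo}.
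\end{proof}

For the general case we use two known results.
\begin{itemize}
\item[(P)] For each $\tau\in16\Z$ and every sufficiently large odd $b$, there is a closed simply connected spin symplectic manifold with signature $\tau$ and $b^+=b$, containing a copy of $N$ whose fiber is symplectic. This is Park's theorem~\cite{Park}, in the form given in~\cite[Theorem 4.2]{Au} and~\cite[Theorem 4.4]{AR}.
\item[(M)] Suppose that $M_1\cs_TM_2$ is a spin fiber sum of simply connected spin manifolds, along square-zero tori with simply connected complements. Then $(M_1\cs_TM_2)\cs\sss\cong M_1\cs M_2\cs2\sss$. This is due to Mandelbaum and Gompf~\cite{Ma,Go-sums}.
\end{itemize}

\begin{proposition}\label{P:geography}
Let $X$ be closed and simply connected, and let $k\geq2$. Then $X\cs n\sss$ is $k$-admissible for every sufficiently large $n$ such that $b^+(X)+n-k$ is odd.
\end{proposition}
\begin{proof}
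Choose $\ell\geq0$ with $\sigma(X)+\ell\in16\Z$, taking $\ell=0$ exactly when $X$ is spin. Use (P) to choose $P_0$ of signature $\sigma(X)+\ell+16k$. Also choose $P_1$ and $P_2$ of signature zero, with $b^+(P_1)=2c-1$ and $b^+(P_2)=2c+1$ for some $c$.

Form the symplectic sum~\cite{Go-sympl} of $E(2k)$ with $P_0$, with $u$ copies of $P_1$ and with $v$ copies of $P_2$. Use parallel fibers of $E(2k)$ that miss its $2k$ nuclei, and choose the gluing framings to match the spin structures. At each stage the sections join to form a sphere meeting the remaining fibers once, so the sum is simply connected and (M) applies. Blow up $\ell$ times, and call the result $Y_{u,v}$. With $M=E(2k)\cs P_0\cs\ell\,\CPbar$, repeated use of (M) gives
\[
Y_{u,v}\cs\sss\cong M\cs uP_1\cs vP_2\cs(u+v+2)\sss .
\]

By Wall's stable classification~\cite{Wall-stable}, there is a $w$ such that $P_1\cs w\sss$ and $P_2\cs w\sss$ are connected sums of copies of $S^2\times S^2$. If $u+v\geq w$, we can convert the copies of $P_1$ and $P_2$ one at a time, and we obtain
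\[
Y_{u,v}\cs k\sss\cong M\cs t\sss,\qquad t=2cu+2(c+1)v+k+1 .
\]
Every sufficiently large $t\equiv k+1\pmod2$ arises in this way. The manifold $M$ has the same signature and type as $X$, and $b^+(M)$ is even. By Wall's theorem again, $X\cs n\sss\cong M\cs t\sss$ for large $n$, where $t=b^+(X)+n-b^+(M)\equiv k+1\pmod 2$.
\end{proof}

\section{Computing the invariants}\label{S:calc}

\subsection{The families over \texorpdfstring{$S^k$}{the k-sphere}}
We use the following special case of the gluing formula~\cite[Theorem 1.1]{BK-glue}. Let $Y'$ have $b^+(Y')\geq2$, and let $\s'$ be a $\mathrm{Spin}^c$ structure of formal dimension zero. Form the fiberwise connected sum of $T^k\times Y'$ with a bundle over $T^k$ whose fiber is $k\sss$. Then the mod $2$ family invariant, for the sum of $\s'$ and the spin structure, is
\begin{equation}\label{E:glue}
\SW(Y',\s')\cdot\langle w_k(H^+),[T^k]\rangle ,
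\end{equation}
where $H^+$ belongs to the second bundle. Suppose that the $i$th monodromy is $r$, acting on the $i$th summand. Then $H^+$ is the sum of the M\"obius bundles of the $k$ circle factors, and the second factor in~\eqref{E:glue} is $1$.

\begin{proposition}\label{P:odd}
Let $Z$ be $k$-admissible, with $k\geq2$. For each $q\geq 1$ there are at least $2q$ structures $\s\in\cS_k$ for which $\langle\swc(\s),a_k[q]\rangle$ is odd.
\end{proposition}
\begin{proof}
Write $Z=Y\cs k\sss$, and let $Y_0\subset Y$ be the complement of the $k$ nuclei. Their boundaries are homology spheres, so $H^2(Z)$ is the orthogonal sum of $H^2(Y_0)$ and the groups $H^2(U_i)$. The homology of $N$ is spanned by square-zero tori. By the adjunction inequality, a basic class of a manifold with $b^+>1$ therefore vanishes on every embedded copy of $N$. In particular, all basic classes of $Y$ lie in $H^2(Y_0)$. Among them is the canonical class $K$, which has formal dimension zero and satisfies $\SW(Y,K)=\pm1$~\cite{Taubes}.

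Let $t_i\in H^2(U_i)$ be dual to $(\varphi_{q_i})_*f_{q_i}$. It is non-zero, has square zero, and is orthogonal to $A$ and $B$. For $0<|\ell|\le q$, consider the characteristic class
\[
c=K+2\ell t_1+2t_2+\cdots+2t_k .
\]
Since $c^2=K^2$, it defines an element $\s\in\cS_k$. We show that $\langle\swc^{\Z/2}(\s),a_k[q]\rangle=1$.

Let $G_i\subset\Diff_\partial(U_i)$ be the stabilizer of $t_i$. It contains $r$ and $r_{q_i}$, and
\[
[b_i]=[r_{q_i}]+[r]\quad\text{in } H_1(BG_i;\Z/2).
\]
By Proposition~\ref{P:families}(1), the mod $2$ homology class of $a_k[q]$ is the image of $[b_1]\times\cdots\times[b_k]$ under $\prod BG_i\to B\Diff(Z,\s)$. Expanding the product writes this class as a sum of $2^k$ torus classes, indexed by subsets $I\subset\{1,\dots,k\}$. The $i$th monodromy of the torus indexed by $I$ is $r_{q_i}$ if $i\in I$, and $r$ otherwise.

Let $Y_I$ be the result of replacing the $i$th nucleus of $Y$ by $N_{q_i}$ for each $i\in I$. The maps $\varphi_{q_i}$ for $i\in I$ give a diffeomorphism $Y_I\cs k\sss\to Z$. It turns every monodromy into the standard map $r$, and it pulls $c$ back to a class $c_I\in H^2(Y_I)$. By~\eqref{E:glue},
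\[
\langle\swc^{\Z/2}(\s),a_k[q]\rangle=\sum_I\SW(Y_I,c_I)\pmod2 .
\]

If some $i$ is missing from $I$, then $c_I$ is non-zero on the $i$th copy of $N$ in $Y_I$, and that term vanishes. For $I=\{1,\dots,k\}$, the logarithmic transform formula~\cite[\S8]{FS} gives the equality of Seiberg--Witten series
\[
\SW_{Y_I}=\SW_Y\cdot\prod_{i=1}^k\ \sum_{|e|\le q_i}\exp(2e\,f^{(i)}),
\]
where $f^{(i)}$ is dual to the $i$th multiple fiber. Here $c_I=K+2\ell f^{(1)}+2f^{(2)}+\dots+2f^{(k)}$. Because the basic classes of $Y$ lie in $H^2(Y_0)$, the coefficient of $\exp(c_I)$ is $\SW(Y,K)=\pm1$.
\end{proof}

\subsection{Raising the degree}

\begin{definition}
Let $m>0$. A class $\theta\in\pi_{k+m}(S^k)$ is \emph{$d$-visible} if there is a homomorphism $\lambda$ from $\cA^d_m$ to a finite abelian $2$-group with $\lambda(\gamma\theta)\ne0$.
\end{definition}

The following statement is pure homotopy theory, and is proved in Section~\ref{S:homotopy}.

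\begin{theorem}\label{T:visible}
Let $d\geq2$ be even. The following classes are $d$-visible:
\begin{enumerate}
\item $\eta\in\pi_{k+1}(S^k)$ and $\eta^2\in\pi_{k+2}(S^k)$, for $k\geq2$;
\item $\nu\in\pi_{k+3}(S^k)$, for $k\geq4$ and $d\geq4$;
\item $\eta^3\in\pi_5(S^2)$, if $8$ divides $d$;
\item some class of finite order in $\pi_{k+m}(S^k)$, whenever $k\geq9$ and $m>0$ is congruent to $7$, $8$, $9$ or $10$ mod $16$;
\item some class in $\pi_{8s+4}(S^2)$, for each $s\geq0$.
\end{enumerate}
\end{theorem}

We also need an algebraic lemma to produce summands.

\begin{lemma}\label{L:algebra}
Let $\Phi\colon G\to F$ be a homomorphism of abelian groups, with $F$ countable, and let $L\subset G$ be a subgroup such that $\Phi(L)$ is infinitely generated.
\begin{enumerate}
\item If $F$ is free, then $G$ has a $\Z^\infty$ summand.
\item If $F$ and $L$ are annihilated by a power of $2$, then $G$ has a $(\Z/2^r)^\infty$ summand for some $r\geq1$.
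\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $\Phi(G)$ is free of infinite rank, so $G\to\Phi(G)$ splits.

For (2), suppose that $2^tF=0$. Write $G[e]$ for the subgroup annihilated by $e$, and put
\[
Q_r=(G[2]\cap2^{r-1}G)/(G[2]\cap2^rG).
\]
Suppose that every $Q_r$ is finite, so that every $G[2]\cap2^rG$ has finite index in $G[2]$. For all $x$ in a finite index subgroup of $G[2^e]$ we can then write $2^{e-1}x=2^{e-1+t}y$, and so $x-2^ty\in G[2^{e-1}]$. By induction on $e$, each $G[2^e]$ has finite image in $G/2^tG$. This makes $\Phi(L)$ finite, which is a contradiction.

So some $Q_r$ is infinite. Choose $g_1,g_2,\ldots\in G$ such that the elements $2^{r-1}g_i$ lie in $G[2]$ and are independent in $Q_r$. They define a map $(\Z/2^r)^\infty\to G$. Its composite with $G\to G/2^rG$ is injective on elements of order two, and hence injective. This composite has a left inverse, because free $\Z/2^r$-modules are injective.
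\end{proof}

\begin{proposition}\label{P:degree}
Let $Z$ be $k$-admissible, with $k\geq2$ and with $d$ as in~\eqref{E:d}. Let $\theta\in\pi_{j+1}(S^k)$ be either the identity of $S^k$ or a $d$-visible class. Then the classes $a_k[q]\circ\theta$, for $q\geq1$, generate a subgroup $L\subset K_j(Z)$ such that $\BF(L)$ is infinitely generated.

If $\theta$ is the identity, then $K_j(Z)$ and $\pi_j(\Diff^0(Z))$ have $\Z^\infty$ summands. If $\theta$ has finite order, then each has a $(\Z/2^r)^\infty$ summand for some $r\geq 1$.
\end{proposition}
\begin{proof}
Proposition~\ref{P:families}(2) shows that $L\subset K_j(Z)$, and also that Theorem~\ref{T:composition} applies. If $\theta$ is the identity, let $\lambda$ be the isomorphism $\cA_0^d\to\Z$. Otherwise let $\lambda$ be as in the definition of visibility. Let $\Phi$ be the result of applying $\lambda$ to every component of $\BF$.

By Theorem~\ref{T:composition} and Proposition~\ref{P:odd}, at least $2q$ components of $\Phi(a_k[q]\circ\theta)$ are odd multiples of $\lambda(\gamma\theta)$, and hence are non-zero. A finitely generated subgroup of a direct sum involves only finitely many components. So $\Phi(L)$, and with it $\BF(L)$, is infinitely generated.

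For the identity, apply Lemma~\ref{L:algebra}(1) to each of the two groups. If $\theta$ has finite order, replace it by an odd multiple of $2$-power order, which is still visible. The map $\theta\mapsto a_k[q]\circ\theta$ is a homomorphism, so $L$ is now annihilated by a power of $2$, and Lemma~\ref{L:algebra}(2) applies.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:stable}]
Put $b=b^+(Z)$, and let $k_0\in\{9,10,11,12\}$ satisfy $k_0\equiv b+1\pmod4$. By Propositions~\ref{P:explicit} and~\ref{P:geography}, we may assume that $b\geq31$ and that $Z$ is $k$-admissible whenever
\[
2\le k\le k_0+12\quad\text{and}\quad k\equiv b+1\pmod2 .
\]
For Theorem~\ref{T:stable} we may assume the same for $2\le k\le p+1$. Only finitely many $k$ are involved, so the required number of stabilizations does not depend on $j$. If $k\le k_0+12$ and $k\equiv k_0\pmod4$, then $d=(b+1-k)/2$ is even and at least $4$.

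\smallskip\noindent\emph{Homotopy groups with $j+1\geq k_0+7$.}
Write
\[
j+1-(k_0+7)=16i+4u+v,\qquad i\geq0,\quad 0\le u,v\le3 .
\]
Then $j+1=k+m$, where $k=k_0+4u$ and $m=16i+7+v$. Theorem~\ref{T:visible}(4) provides a visible class of finite order in $\pi_{j+1}(S^k)$. Proposition~\ref{P:degree} then gives the required summands.

\smallskip\noindent\emph{Homotopy groups with $j+1<k_0+7$.}
Write $j+1=k+m$ with $k\equiv k_0\pmod4$ and $0\le m\le3$. If $k\geq4$, apply Proposition~\ref{P:degree} with $\theta$ equal to the identity, $\eta$, $\eta^2$ or $\nu$, according to the value of $m$. This covers every $j\geq6$. If $k\geq5$, and in particular if $j\geq7$, the last three classes have finite order, so we obtain summands.

When $b\equiv1\pmod{16}$ we have $k\equiv2\pmod4$, and the only remaining case with $j\geq1$ is $k=2$. Here $d=(b-1)/2$ is divisible by $8$. So for $j=1,2,3,4$ we may use the identity, $\eta$, $\eta^2$ and $\eta^3$ on $S^2$. The last two have finite order, so we obtain summands except when $j=2$. This proves item (1) of both theorems.

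\smallskip\noindent\emph{Homology in all degrees.}
If $b$ is odd, then $Z$ is $2$-admissible. By Proposition~\ref{P:degree}, there is a homomorphism $\Phi$ from $\pi_1(\Diff^0(Z))$ to a countable free abelian group $F$, and there are topologically trivial loops $\alpha_1,\alpha_2,\dots$ with linearly independent images. Realize $\Phi$ by a map to $K(F,1)$. This induces a homomorphism
\[
H_j(\Diff^0(Z))\to H_j(K(F,1))=\Lambda^jF
\]
with free target. For $i_1<\dots<i_j$, the pointwise product of $\alpha_{i_1},\dots,\alpha_{i_j}$ is a map $T^j\to\Diff^0(Z)$ that is null-homotopic in $\Homeo^0(Z)$. Its fundamental class is sent to $\Phi(\alpha_{i_1})\wedge\dots\wedge\Phi(\alpha_{i_j})$. These elements are independent, so Lemma~\ref{L:algebra}(1) proves item (2) of both theorems.

\smallskip\noindent\emph{Item (3) of Theorem~\ref{T:stable}.}
Take $k=j+1$. By Proposition~\ref{P:odd}, the homomorphism~\eqref{E:swtotal} has infinitely generated image on the span of the topologically trivial classes $a_k[q]$. Apply Lemma~\ref{L:algebra}(1) to it, to its composites with the maps
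\[
\pi_j(\Diff^0(Z))\to H_j(\Diff^0(Z))\to H_{j+1}(B\TDiff(Z)),
\]
and to the restrictions of these three homomorphisms to the kernels. Here the first map is the Hurewicz map and the second is the homology suspension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:K3}]
The manifold $K3\cs2\sss$ is $2$-admissible, with $d=2$. Apply Proposition~\ref{P:degree} to the classes of Theorem~\ref{T:visible}(5).
\end{proof}

\section{Applications to embeddings and positive scalar curvature}\label{S:apps}

For each degree $j$ in Theorem~\ref{T:apps}, the proof above selected some $k\le24$ and some $\theta\in\pi_{j+1}(S^k)$. We use the corresponding subgroup $L$ of Proposition~\ref{P:degree}.

\begin{proof}[Proof of Theorem~\ref{T:apps}(1)]
Let $Z'=Z\cs\sss$, with the sum taken outside $W_k$. Let $G\subset\Diff(Z')$ be the subgroup fixing pointwise a tubular neighborhood of the new sphere $S^2\times\mathrm{pt}$. The restriction fibration gives an exact sequence
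\[
\pi_{j+1}(\Emb(S^2\times D^2,Z'))\to\pi_j(G)\to\pi_j(\Diff(Z')).
\]
The classes $a_k[q]\circ\theta$ are supported in $W_k$, so they define elements of $\pi_j(G)$. By Proposition~\ref{P:families}(3), these elements come from the group on the left. Surgery on the sphere defines a homomorphism $G\to\Diff(Z)$, which carries them to the generators of $L$. Hence the group on the left is infinitely generated.

The fiber of $\Emb(S^2\times D^2,Z')\to\Emb(S^2,Z')$ is homotopy equivalent to the space of maps $S^2\to O(2)$. Its homotopy groups are finitely generated, and the result follows.
\end{proof}

For positive scalar curvature there is one further point. In families with more than $b^+$ parameters, reducible solutions cannot be avoided by general position. We exclude them by the sign of $c_1^2$.

\begin{proof}[Proof of Theorem~\ref{T:apps}(2)]
By~\eqref{E:d}, every $\s\in\cS_k$ satisfies
\[
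c_1(\s)^2=4\,(b^+(Z)+1-k)+\sigma(X).
\]
For large $n$ this is positive for all $k\le24$. Consider data $(g',0)$ with $g'\in\cR(Z)$. There are no irreducible solutions, by the Weitzenb\"ock formula. There are no reducible ones, since a class of positive square has no anti-self-dual representative. So $g'\mapsto(g',0)$ maps $\cR(Z)$ into $\Pi^\emptyset$.

Take $\varpi_0=(g,0)$ in Definition~\ref{D:BF}. Then $\BF$ factors through $\pi_j(\cR(Z),g)$. That group therefore has an abelian quotient containing the infinitely generated group $\BF(L)$, and so it is infinitely generated. The same factorization holds for any $\Diff(Z)$-invariant subspace of $\cR(Z)$ containing $g$, and this gives the statement about Ricci curvature.
\end{proof}

\section{Proof of the visibility theorem}\label{S:homotopy}

It remains to prove Theorem~\ref{T:visible}. Most of the classes can be seen without the circle action. Only the $3$-stem requires it.

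\subsection{Multiples of \texorpdfstring{$\gamma$}{the generator}}
The following calculations are essentially contained in~\cite[\S3]{BF} and~\cite[\S4]{Bauer}.

\begin{lemma}\label{L:gamma}
Let $d\geq2$ be even.
\begin{enumerate}
\item The forgetful map $\cA_m^d\to\pi^s_{m+1}$ sends $\gamma\theta$ to $\eta\theta$.
\item If $d\geq4$, then $\cA_3^d$ is finite, and the order of $\gamma\nu$ is divisible by $\gcd(d,24)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map~\eqref{E:gamma} attaches the top cell of $\CP^d/\CP^{d-2}$. If $x$ is the hyperplane class, then $Sq^2x^{d-1}=(d-1)x^d\neq0$. So this map is stably $\eta$, which gives (1).

For (2), use~\eqref{E:gysin}. The group $\pi_s^{2d-5}(\CP^{d-1})$ is finite, because $\CP^{d-1}$ has no odd cohomology. By the Pontryagin--Thom construction, it is the bordism group of $3$-manifolds $M$ equipped with a map $h\colon M\to\CP^{d-1}$ and a stable isomorphism $TM\cong h^*T\CP^{d-1}$. The class $t\gamma\nu$ is given by a framed manifold representing $t\nu$, with $h$ constant.

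Suppose that this bounds $(Q,h)$. Since $d$ is even, $\CP^{d-1}$ is spin, and so $Q$ has a spin structure extending the one given by the framing. Its relative Pontryagin number is $d\,y^2$, where $y=h^*x\in H^2(Q,\partial Q)$. The number $y^2$ is even, as one sees by capping off $Q$ with a spin manifold. On the other hand, a spin manifold whose framed boundary represents $t\nu$ has relative Pontryagin number $\pm2t$ mod $48$. (This is Rokhlin's description of the isomorphism $\pi_3^s\cong\Z/24$.) Hence $t\in d\Z+24\Z$.
\end{proof}

\subsection{Periodic elements on a fixed sphere}
We now need classes $\theta$ with $\eta\theta\neq0$ in arbitrarily high stems, all defined on one sphere. Such classes are familiar to homotopy theorists, and we derive what we need from Adams' work.

Let $M(t)=S^0\cup_te^1$ be the Moore spectrum, with inclusion $i\colon S^0\to M(t)$ and projection $\pi\colon M(t)\to S^1$. We use the following results from~\cite[\S12]{Adams}.
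\begin{itemize}
\item[(A1)] For $t=2$ and $t=16$ there is a stable map $v\colon\Sigma^8M(t)\to M(t)$ inducing an isomorphism in complex, and hence in real, $K$-theory. It is obtained from an element of order $t$ in $\pi_7^s$.
\item[(A2)] For $t=16$ and $s\geq1$, the complex $e$-invariant of $\pi v^si\in\pi^s_{8s-1}$ has order $16$.
\item[(A3)] For $s\geq0$ there is a class $\mu_{8s+1}\in\pi^s_{8s+1}$ with non-zero image in $\pi_{8s+1}KO$, and $\eta^2\mu_{8s+1}$ has real $e$-invariant $1/2$.
\end{itemize}

\begin{lemma}\label{L:eta}
We have $\eta^2x\ne0$ in each of the following cases:
\begin{enumerate}
\item $x\in\pi^s_{8s-1}$, where $s$ is odd and the complex $e$-invariant of $x$ has order $16$;
\item $x\in\pi^s_{8s+1}$ has non-zero image in $\pi_{8s+1}KO$.
\end{enumerate}
\end{lemma}
\begin{proof}
Complete $KO$ at $2$, and let $J$ be the fiber of $\psi^3-1\colon KO\to KO$. There is an exact sequence of $\pi_*^s$-modules
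\[
\pi_{e+1}KO\xrightarrow{\psi^3-1}\pi_{e+1}KO\xrightarrow{\ \partial\ }\pi_eJ\to\pi_eKO .
\]
The unit map $\pi_e^s\to\pi_eJ$ is the $2$-primary real $e$-invariant when $e\equiv3\pmod4$. This agrees with the complex $e$-invariant when $e\equiv7\pmod8$.

In case (1), let $z$ generate $\pi_{8s}KO$. Then $\psi^3z=3^{4s}z$, and $3^{4s}-1$ is $16$ times an odd number. So $\pi_{8s-1}J\cong\Z/16$ is generated by $\partial z$, and $x$ maps to an odd multiple of $\partial z$. Therefore $\eta^2x$ maps to $\partial(\eta^2z)$. This is non-zero, because $\eta^2z$ generates $\pi_{8s+2}KO\cong\Z/2$, on which $\psi^3-1$ vanishes.

In case (2), the image of $x-\mu_{8s+1}$ in $\pi_{8s+1}J$ lies in $\partial(\pi_{8s+2}KO)$. This subgroup is annihilated by $\eta$, since $\pi_{8s+3}KO=0$. So $\eta^2x$ and $\eta^2\mu_{8s+1}$ have the same image in $\pi_{8s+3}J$, and it is non-zero by (A3).
\end{proof}

\begin{proposition}\label{P:periodic}
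There are classes $\rho_s\in\pi_{8s+8}(S^9)$ for odd $s\geq1$, and $\xi_s\in\pi_{8s+4}(S^3)$ for all $s\geq0$, such that $\eta^2\rho_s$ and $\eta^2\xi_s$ are stably non-zero.
\end{proposition}
\begin{proof}
Let $P^e=S^{e-1}\cup_tD^e$ be the Moore space. By the Freudenthal theorem, a stable map from a complex of dimension at most $2c+1$ to a $c$-connected complex is induced by an actual map. Since $P^{11}$ is $9$-connected, $v$ is realized by a map $P^{19}\to P^{11}$. By suspension, it is realized by a map $P^{e+8}\to P^e$ for every $e\geq11$. Since $S^9$ is $8$-connected, $\pi v$ is realized by a map $P^{17}\to S^9$.

Take $t=16$, and define $\rho_s$ to be the composite
\[
S^{8s+8}\xrightarrow{\ i\ }P^{8s+9}\xrightarrow{v^{s-1}}P^{17}\xrightarrow{\ \pi v\ }S^9 .
\]
Its stable class is $\pi v^si$, so (A2) and Lemma~\ref{L:eta}(1) apply.

Now take $t=2$, and put $\xi_0=\eta$. By Toda~\cite[Theorem 7.2]{Toda}, the group $\pi_9^s$ is generated by $\nu^3$, $\eta\varepsilon$ and the stable class of an element $\xi_1\in\pi_{12}(S^3)$ of order two. The classes $\nu\in\pi_3^s$ and $\varepsilon\in\pi_8^s$ map to zero in $\pi_*KO$, so (A3) forces $\xi_1$ to have non-zero image. Extend $\xi_1$ to a map $\bar\xi\colon P^{13}\to S^3$, and define $\xi_s$ for $s\geq 1$ to be the composite
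\[
S^{8s+4}\xrightarrow{\ i\ }P^{8s+5}\xrightarrow{v^{s-1}}P^{13}\xrightarrow{\ \bar\xi\ }S^3 .
\]
Let $z\in\pi_{8s-8}KO$ be the Bott generator. The group $KO_{8s-8}(M(2))\cong\Z/2$ is generated by $i_*z$. Since $v$ is a $KO$-equivalence, this generator is the image of $v^{s-1}i$. So the image of $\xi_s$ in $\pi_{8s+1}KO$ is $z$ times the image of $\xi_1$, which is non-zero. Lemma~\ref{L:eta}(2) now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:visible}]
By Lemma~\ref{L:gamma}(1), a class $\theta$ in a positive stem $m$ is visible whenever $\eta\theta\neq0$. In that case we take $\lambda$ to be the forgetful map followed by projection to the $2$-primary part of $\pi^s_{m+1}$. Item (1) follows, since $\eta^2$ and $\eta^3$ are non-zero.

For item (4), let $s=2i+1$. The classes $\rho_s$, $\rho_s\circ\eta$, $\xi_s$ and $\xi_s\circ\eta$ lie in the stems $16i+7$, $16i+8$, $16i+9$ and $16i+10$. By Proposition~\ref{P:periodic}, each has non-zero product with $\eta$. They lie in positive stems of odd-dimensional spheres, so they have finite order, and they suspend to $S^k$ for every $k\geq9$. For item (5), compose $\xi_s$ with the Hopf map $S^3\to S^2$.

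For items (2) and (3), take $\lambda$ to be the projection of the finite group $\cA_3^d$ to its $2$-primary part. By Lemma~\ref{L:gamma}(2), $\gamma\nu$ has even order, so $\nu$ is visible. If $8$ divides $d$, then $8$ divides the order of $\gamma\nu$. In that case $\gamma\eta^3=12\gamma\nu$ has order exactly two, so $\eta^3$ is visible.
\end{proof}

\end{document}
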